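\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\T{\mathcal T}
\def\K{\mathcal K}
\def\I{\mathcal I}
\def\J{\mathcal J}
\def\G{\mathsf G}
\def\sS{\mathsf S}
\def\e{\mathsf e}
\def\la{\langle}
\def\ra{\rangle}
\def\dg{\dot\gamma}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{The rate of mixing of the Weil-Petersson geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every moduli space of Riemann surfaces of complex dimension at least $2$, correlations of H\"older functions under the Weil-Petersson geodesic flow are $O(t^{-8+\delta})$ for every $\delta>0$. No exponent larger than $8$ works for all H\"older functions. The flow satisfies the central limit theorem.
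\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the speed at which the Weil-Petersson geodesic flow mixes. We show that the speed is polynomial, with exponent $8$, on every moduli space of complex dimension at least $2$.

Let $S$ have genus $g$ and $n$ punctures, let $\T$ be its Teichm\"uller space with the Weil-Petersson (WP) metric, and let $\mathcal M^1=T^1\T/\mathrm{MCG}(S)$, with the Sasaki distance. The metric is incomplete, but almost every geodesic exists for all time, and the geodesic flow $\varphi_t$ preserves the Liouville probability measure $m$. Set
$$\Cor_t(F,G)=\int F\cdot G\circ\varphi_t\,dm-\int F\,dm\int G\,dm.$$

Burns, Masur and Wilkinson \cite{BMW} proved that $\varphi_t$ is ergodic and Bernoulli, so that $\Cor_t\to0$, and they asked for the rate. With Matheus, they showed that the rate is exponential when $3g-3+n=1$ \cite{BMMW2}. In all other cases they showed that a bound $O(t^{-\gamma})$ for $C^\vartheta$ functions forces $\gamma\le8+2\vartheta$, and they asked whether any polynomial bound holds \cite{BMMW1}. To our knowledge no rate has been established in these cases. For instance, Gadre and Matheus \cite{GM} take polynomial mixing as a hypothesis there. Polynomial rates are known for some closed surfaces of nonpositive curvature \cite{LMM}.

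Our main result is the following.

\begin{mainthm}\label{t=main}
Assume $3g-3+n\ge2$. Let $\mathcal C(t)$ be the supremum of $|\Cor_t(F,G)|$ over all $F,G\colon\mathcal M^1\to[-1,1]$ with Lipschitz constant at most $\exp(t^{1/4})$. There is $c>0$ such that, for every $\delta>0$ and all large $t$,
$$c\,t^{-8}\le\mathcal C(t)\le t^{-8+\delta}.$$
In particular, for every $\vartheta\in(0,1]$ and $\delta>0$ there is $C$ such that
$$|\Cor_t(F,G)|\le C\,t^{-8+\delta}\,\|F\|_{C^\vartheta}\|G\|_{C^\vartheta}\qquad(t\ge1).$$
\end{mainthm}

The functions need not vanish near the boundary or be smooth along the flow. The new part of the theorem is the upper bound; the lower bound is the example of \cite{BMMW1}. We do not remove the loss $t^\delta$. For one fixed H\"older class, the best exponent is located only between $8$ and $8+2\vartheta$.

\begin{mainthm}\label{t=clt}
Assume $3g-3+n\ge2$, and let $F$ be H\"older with mean zero. Then $T^{-1/2}\int_0^TF\circ\varphi_t\,dt$ converges in law to the centered normal distribution of variance $2\int_0^\infty\Cor_t(F,F)\,dt\ge0$.
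\end{mainthm}

The proof has two parts. Section~\ref{s=criterion} reduces mixing to a bound on the measure of orbits that stay near the boundary. We add very small noise to the flow, which hardly changes correlations, and prove a weak Poincar\'e inequality for the noisy flow in the spirit of \cite{RW}. A function that violated this inequality would be nearly constant along both stable and unstable directions. We exclude this by writing the function as the divergence of a vector field tangent to the contact distribution, and splitting that field into stable and unstable parts. The splitting is borrowed from Ruelle's linear response formula \cite{Ru}. The use of the contact structure to obtain rates goes back to Dolgopyat and Liverani \cite{Do,Li}.

Section~\ref{s=exc} bounds the time spent near the boundary. The difficulty is that a geodesic can remain there by pinching one curve after another. We show that a rapid succession of large excursions is very unlikely, by comparing the geodesic with one that receives a small random twist at the start of each excursion. The comparison of measures rests on an estimate for Jacobi determinants that needs no hyperbolicity (Proposition~\ref{p=det}). The geometric input is work of Wolpert, Wolf and McMullen.

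\subsection*{The case of one short curve}

The following heuristic, which underlies the example in \cite{BMMW1}, explains the exponent. Let $f$ be the square root of the length of a short curve, and let $r$ be the component of the velocity normal to the corresponding boundary stratum. The stratum repels geodesics, with $f''$ of order at least $f^3$. To stay near it for time $t$, a geodesic needs $f\lesssim1/t$ and $r\lesssim1/t^2$. Each of these conditions has probability about $t^{-4}$.

\section{Background on Weil-Petersson geometry}

Let $d=6g-6+2n\ge4$. Fix a torsion-free subgroup $\Gamma$ of finite index in $\mathrm{MCG}(S)$, and put $N=\T/\Gamma$ and $V=T^1N$. Functions on $\mathcal M^1$ lift to $V$, so we work there. The notation $\lesssim$, $\asymp$, $O(\cdot)$ allows constants depending on $N$ and on fixed parameters such as $\delta$. A constant $C$ in an exponent depends only on $S$. The time parameters $T$ and $\tau$ are always large.

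\subsection{Length functions}

A tangent vector $u$ at $X\in\T$ is a harmonic Beltrami differential. We write $|u|$ for its WP norm and $\|u\|$ for its supremum norm. In integrals on $X$, bars denote the pointwise modulus.

For a simple closed curve $\alpha$ of length $\ell_\alpha$, put $f_\alpha=\ell_\alpha^{1/2}$ and $\lambda_\alpha=\grad f_\alpha$. Let $\pi_\alpha$ be the orthogonal projection to the complex line $L_\alpha$ spanned by $\lambda_\alpha$. Fix a small $c_0>0$, and call $\alpha$ \emph{short} if $f_\alpha\le2c_0$. Short curves are disjoint, so there are at most $d/2$ of them. Put $\rho=\min(1,\min_\alpha f_\alpha)$.

We use the following results of Wolpert \cite{W2,W3,W4}; see also \cite[\S4]{BMW}. The metric is K\"ahler and negatively curved. Any two points of $\T$ are joined by a unique geodesic. Each $f_\alpha$ is convex, and $|d\log\ell_\alpha(u)|\le\|u\|$. For disjoint or equal curves of bounded length, $\la\lambda_\alpha,J\lambda_\beta\ra=0$ and
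\begin{equation}\label{e=wolpert}
\la\lambda_\alpha,\lambda_\beta\ra=\frac{\delta_{\alpha\beta}}{2\pi}+O(f_\alpha^3f_\beta^3),\qquad
\nabla_u\lambda_\alpha=\frac3{f_\alpha}\la u,J\lambda_\alpha\ra J\lambda_\alpha+O(f_\alpha^3|u|).
\end{equation}
Hence $\rho$ is Lipschitz and $|\nabla\pi_\alpha|\lesssim f_\alpha^3$.

The Laurent expansion in a collar \cite[\S3]{W4} shows that $u$ is constant along a short geodesic $\alpha$, in Fermi coordinates, up to $O(e^{-c/\ell_\alpha}|u|)$. It also gives
\begin{equation}\label{e=norms}
\|u\|\asymp|u|+\sum_{\alpha\text{ short}}|\pi_\alpha u|/f_\alpha\lesssim|u|/\rho.
\end{equation}
So parallel transport along a path of bounded $\|\cdot\|$-length changes $\|\cdot\|$ by a bounded factor.

Since the WP volume is Euclidean in Fenchel-Nielsen coordinates, for $x\le c_0$, $y\le1$ and $T\ge1$ we have
\begin{equation}\label{e=vol}
m\{v:f_\alpha\le x,\ |\pi_\alpha v|\le y\text{ for some }\alpha\}\asymp x^4y^2,\qquad
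m\{\min_{[0,T]}\rho\circ\varphi_t\le x\}\lesssim Tx^3.
\end{equation}
The second bound follows from the first by sampling the orbit at time intervals $x$. The injectivity radius of $N$ is $\gtrsim\rho^3$ \cite[\S6]{BMW}, and $\{\rho\ge\epsilon\}$ is connected for small $\epsilon$ \cite{JW}.

Let $\mathsf D=-2(\Delta-2)^{-1}$ on $X$. Its kernel is $\gtrsim e^{-2\dist}$. Let $X_0$ be $X$ with fixed small cusp neighborhoods removed, so that $X_0$ carries half of $\int_X|\mu|^2$ for every harmonic $\mu$.

\subsection{Curvature}

Part (a) of the next lemma is close to \cite{W5} and is proved by the method of \cite[\S5]{BMW}. Part (c) is due to Wolpert \cite{W6}.

\begin{lemma}\label{l=curv}
\begin{enumerate}
\item[(a)] For each $k\ge0$, the value of $\nabla^kR$ on $k+4$ vectors is bounded by a constant times the product of their norms. Here $|\cdot|$ is used for any chosen two of the four arguments of $R$, and $\|\cdot\|$ for all other vectors.
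\item[(b)] If $\beta$ is short, then $|R(\lambda_\beta,\cdot,\cdot,\cdot)|\lesssim f_\beta^{-2}$. Moreover $|R(u_1,\dots,u_4)|\lesssim f_\beta\prod|u_i|$ if one $u_i$ lies in $L_\beta$ and another lies in $L_\beta^\perp$, or in $L_\alpha$ for a short curve $\alpha\ne\beta$.
\item[(c)] All sectional curvatures are at most $-c\rho^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use the chart $\mu\mapsto X_\mu$ on the ball $\|\mu\|<1/4$ in $B=T_X\T$. By McMullen \cite[Theorems 2.2 and 7.1]{Mc}, the K\"ahler form has a primitive that extends to a holomorphic $1$-form on quasifuchsian space. Its value at $(X',X'')$ is a quadratic differential on $X'$ of universally bounded supremum norm. By elliptic regularity, the quasiconformal map $X\to X_\mu$ has bounded hyperbolic Jacobian. So the value of this form on the coordinate vector $u$ is a holomorphic function of $(\mu,\bar\mu')$ bounded by $C\int_X|u|$.

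The metric is a first derivative of this function. By Cauchy's estimates, each derivative at $0$ of $\la u,u'\ra_{X_\mu}$ is $O(\int_X|u|)$ times the supremum norms of the remaining arguments. The Bergman projection to $B$ is universally bounded on $L^1$ and $L^\infty$, so the norm on $B$ dual to the $L^1$ norm is comparable to $\|\cdot\|$. Hence the Christoffel symbols and their derivatives at $0$ are bounded multilinear maps for $\|\cdot\|$, and so is $\nabla^kR\colon B^{k+3}\to B$. By the symmetries of $R$, we may put the $L^1$ norm on any one of its four arguments. Compose with the Bergman projection and apply the Riesz-Thorin theorem.

(b) The vectors $\lambda_\alpha$ of a Bers pants decomposition form a uniformly nondegenerate complex frame. In this frame Wolpert \cite[Theorem 15]{W4} proves that $R_{\alpha\bar\beta\gamma\bar\delta}=O(f_\alpha f_\beta f_\gamma f_\delta)$ if no three indices agree. He also proves that the Hermitian form $R(\lambda_\alpha,\bar\lambda_\alpha,u,\bar u)$ is a constant multiple of $f_\alpha^{-2}|\la\!\la\lambda_\alpha,u\ra\!\ra|^2$, up to $O(f_\alpha^2|u|^2)$, where $\la\!\la\,,\ra\!\ra$ is the Hermitian pairing.

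Thus $R_{\alpha\bar\alpha\alpha\bar\alpha}=O(f_\alpha^{-2})$, and polarization gives $R_{\alpha\bar\alpha\alpha\bar\beta}=O(f_\alpha)$ for $\beta\neq\alpha$. The Hermitian form is semidefinite, so Cauchy-Schwarz also gives $R_{\alpha\bar\alpha\alpha\bar\beta}=O(f_\beta)$. Therefore each component involving $\beta$ and another index is $O(f_\beta)$. Finally, a unit vector in $L_\beta^\perp$ has $\lambda_\beta$-coefficient $O(f_\beta^3)$.

(c) Let $\mu_1,\mu_2$ be orthonormal, and put $y=\operatorname{Im}(\mu_1\bar\mu_2)$ and $b=\int_Xy$. By the Tromba-Wolpert formula \cite{W1}, minus the sectional curvature is a constant multiple of
$$\frac12\iint\mathsf D(z,z')\,|\mu_1(z)\mu_2(z')-\mu_2(z)\mu_1(z')|^2+4\int y\,\mathsf Dy.$$
On $X_0\times X_0$ the kernel is $\gtrsim\rho^C$, so the first term is $\gtrsim\rho^C(1-b^2)$. The second is $\gtrsim b^2$, since $\mathsf D$ is a positive operator that fixes constants.
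\end{proof}

In particular, in normal coordinates on balls of radius $c\rho^C$, the metrics of $N$ and $V$ have all derivatives bounded by powers of $1/\rho$.

\subsection{The Hessian of length}

Put $K_\alpha=f_\alpha^3J\lambda_\alpha=\frac14J\grad\ell_\alpha^2$. The flow of this field is a Fenchel-Nielsen twist. It preserves the K\"ahler form and the lengths of curves that do not cross $\alpha$.

\begin{lemma}\label{l=hess}
\begin{enumerate}
\item[(a)] If $\alpha$ is short, then the Lie derivative of the metric along $K_\alpha$ and its first covariant derivative are $O(\rho^{-C}e^{-c/\ell_\alpha})$.
\item[(b)] Suppose that $\rho\le\epsilon'<\epsilon\le c_0$ at $X$ and that no $f_\beta$ lies in $(\epsilon',\epsilon]$. Then for each unit vector $v$ at $X$ there is $\alpha$ with $f_\alpha\le\epsilon'$ and $\Hess\ell_\alpha(v,v)\ge\epsilon^C\ell_\alpha^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
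Wolf's formula \cite[Theorem 1.1]{Wf} states that, with $s$ the arclength on $\alpha$,
$$d\ell_\alpha(\mu)=\int_\alpha\operatorname{Re}\mu,\qquad
\Hess\ell_\alpha(\mu,\mu)=\int_\alpha\mathsf D|\mu|^2+\int_\alpha\operatorname{Im}\mu\cdot(1-\partial_s^2)^{-1}\operatorname{Im}\mu.$$
It holds with cusps as well: its derivation uses only the second variation of the hyperbolic metric and a computation along $\alpha$.

(a) If $\mu_0$ is the mean of $\mu$ on $\alpha$, we get
$$\tfrac12\Hess\ell_\alpha^2(\mu,\mu)=\ell_\alpha\int_\alpha\mathsf D|\mu|^2+\ell_\alpha^2|\mu_0|^2+O(e^{-c/\ell_\alpha}|\mu|^2).$$
The main terms are invariant under $J$, which gives the bound on the Lie derivative. Complex length extends $\ell_\alpha$ holomorphically to quasifuchsian space with positive real part, so $|\nabla^k\ell_\alpha|\lesssim\rho^{-k}$ by Cauchy's estimates. Interpolation between derivatives of orders $0$ and $2$ gives the bound on the covariant derivative.

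(b) By the collar lemma, each point of $X_0$ is within $\log(1/\ell_\alpha)+C\log(1/\epsilon)$ of some $\alpha$ with $f_\alpha\le\epsilon'$. Now use $\Hess\ell_\alpha(\mu,\mu)\gtrsim\int_X|\mu|^2e^{-2\dist(\cdot,\alpha)}$.
\end{proof}

\section{Jacobi fields and Jacobi determinants}

Let $\gamma\colon[0,l]\to\T$ be a geodesic of speed $\asymp1$. Put $\K=-R(\cdot,\dg)\dg$, so that $0\le\K\lesssim\|\dg\|^2$. The index form is
$$\I(W)=\int_0^l|W'|^2+\la\K W,W\ra.$$
Let $\mathsf A_\pm$ solve $\mathsf A''=\K\mathsf A$, with $\mathsf A_+(0)=\mathsf A_-(l)=0$ and $\mathsf A_+'(0)=-\mathsf A_-'(l)=1$. The operators $U_\pm=\pm\mathsf A_\pm'\mathsf A_\pm^{-1}$ are symmetric and positive, and they satisfy $\pm U_\pm'=\K-U_\pm^2$. The \emph{Jacobi determinant} $\J=\det\mathsf A_+(l)$ is the Jacobian of $\dg(0)\mapsto\gamma(l)$.

\subsection{Variation of the determinant}

Let $\gamma_s$ be a variation through geodesics, with Jacobi field $Y$. Put
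$$w=\|Y\|\,\|\dg\|+\|Y'\|.$$
By Lemma~\ref{l=curv}(a), the operator $R(Y,\dg)$ has norm $O(w)$. The next lemma is a form of Glaeser's inequality \cite{Gl}.

\begin{lemma}\label{l=glaeser}
We have $|\la(\nabla_s\K)u,u\ra|\lesssim w\,|u|\,\la\K u,u\ra^{1/2}$. Consequently, if $W$ is parallel in $s$, then
$$|\partial_s\I(W)|\lesssim\int w\,|W|\,\bigl(|W'|^2+\la\K W,W\ra\bigr)^{1/2}.$$
\end{lemma}

\begin{proof}
Fix $t$ and a unit vector $u$. Transport $u$, $\dg$ and $Y'$ along $r\mapsto\exp(rY)$, and let
$$h(r)=-\la R(u,\dg+rY')(\dg+rY'),u\ra\ge0.$$
By Lemma~\ref{l=curv}(a), $h(0)\lesssim\|\dg\|^2$, and $|h''|\lesssim w^2$ for $|r|\le c\|\dg\|/w$. For positive $r$ in this range, Taylor's formula gives $|h'(0)|\le h(0)/r+Cw^2r$. Take $r=c'\sqrt{h(0)}/w$. For the last assertion, use also $\nabla_sW'=R(Y,\dg)W$.
\end{proof}

\begin{proposition}\label{p=det}
Let $\G=(U_++U_-)^{-1}$, $\sS=\G U_+$ and $\Theta=(\tr\G\K\G)^{1/2}+|\sS-\sS^T|$. Then
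$$|\partial_s\log\J|\lesssim\int_0^lw\,\Theta\lesssim\Bigl(l\int_0^lw^2\Bigr)^{1/2}.$$
\end{proposition}

\begin{proof}
The Riccati equations give
$$\G'=\sS+\sS^T-1,\qquad\G''=\K\G+\G\K-2U_+\G U_-,\qquad(\sS-\sS^T)'=[\G,\K].$$
Both $\G$ and $\sS-\sS^T$ vanish at $0$ and $l$.

The operator $\G$ is the diagonal of the Dirichlet Green function of $-\partial_t^2+\K$. So in a frame that is parallel along each $\gamma_s$, variation of constants gives $\partial_s\log\J=\int\tr(\G\,\partial_s\K)$. In this frame $\partial_s\K=\nabla_s\K+[\K,\Omega]$, where $\Omega'=-R(Y,\dg)$. Lemma~\ref{l=glaeser}, applied to the eigenvectors of $\G$, gives
$$|\tr(\G\nabla_s\K)|\lesssim w(\tr\G\K\G)^{1/2}.$$
Also $\int\tr(\G[\K,\Omega])=-\int\tr((\sS-\sS^T)\Omega')$. This proves the first inequality.

The eigenvalues of $\sS$ lie in $[0,1]$. Integrating $\tr(\G\G'')$ by parts, we obtain
$$\int\tr(\G'^2)+2\int\tr(\G\K\G)=2\int\tr\sS(1-\sS)\le dl/2.$$
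In the Hilbert-Schmidt norm, $|\sS-\sS^T|^2=|\G'+1|^2-4\tr\sS^2\le|\G'+1|^2$. Hence $\int\Theta^2\lesssim l$.
\end{proof}

\subsection{Spheres}

Now let $\gamma=\gamma_v$ have unit speed and join $p$ to $q$, with $l\ge1$. Put $j(p,q)=\J/l$, which is symmetric in $p$ and $q$. Polar coordinates and the constancy of the Wronskian give, for $x$ on $\gamma$,
\begin{equation}\label{e=polar}
dm(v)\,dl=\mathrm{const}\cdot\frac{dp\,dq}{j(p,q)},\qquad
j(p,q)=j(p,x)\,j(x,q)\det(U_++U_-)|_{\dg^\perp}.
\end{equation}
For a large constant $C_1$, define
$$\nu(v)^{-1}=\inf_{s\ge0}\bigl(s+C_1\rho(\varphi_sv)^{-C_1}\bigr),\qquad
D_l(v)=\int_0^le^{-\int_0^t\nu(\varphi_sv)ds}\,(\rho^{-3}\nu^{-1})(\varphi_tv)\,dt.$$
The infimum is over the times at which the flow is defined. Note that $\rho^{C_1}\lesssim\nu\le1$.

\begin{lemma}\label{l=sphere}
On $\dg^\perp$ we have $\nu(\varphi_tv)\le U_-(t)\lesssim\rho^{-1}+(l-t)^{-1}$. If $p$ moves with unit speed on the sphere about $q$, then
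$$|Y(t)|+\rho\,|Y'(t)|\lesssim e^{-\int_0^t\nu},\qquad|\partial_s\log j|+|\nabla_sU_-(0)|\lesssim D_l(v).$$
\end{lemma}

\begin{proof}
The number $\la U_-(t)u,u\ra$ is the least index of a field on $[t,l]$ with end values $u$ and $0$. Examining an interval of length $c\rho$ gives the upper bound and, by Lemma~\ref{l=curv}(c), the lower bound $\rho^{C_1}/C_1$. Since $(U_-^{-1})'\ge-1$, it follows that $U_-\ge\nu$. This bounds $|Y|$. The Jacobi equation on an interval of length $c\rho$ then bounds $|Y'|$.

Thus $w\lesssim\rho^{-2}e^{-\int\nu}$. The direction $\dg$ contributes nothing to $\Theta$. On $\dg^\perp$ we have $\G\le1/\nu$, and one of $U_\pm$ is $O(1/\rho)$. So $\Theta\lesssim1/(\rho\nu)$, and Proposition~\ref{p=det} bounds $\partial_s\log j$. To bound $\nabla_sU_-(0)$, apply Lemma~\ref{l=glaeser} to the minimizing field $W$, which satisfies $|W|+\rho|W'|\lesssim1$.
\end{proof}

\section{A criterion for polynomial mixing}\label{s=criterion}

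Consider the following property, which will be verified in Section~\ref{s=exc}.
\begin{itemize}
\item[(E)] For every $\delta>0$ there is $c>0$ such that, for $T$ large and $v$ outside a set of measure $T^{-8+\delta}$, at most $T^{1-c}$ of the intervals $[i,i+1]\subset[0,T]$, $i\in\mathbb Z$, contain a time with $\rho(\varphi_tv)\le T^{-\delta}$.
\end{itemize}

\begin{theorem}\label{t=criterion}
Property \textup{(E)} implies the upper bound for $\mathcal C(t)$ in Theorem~\ref{t=main}, for functions on $V$.
\end{theorem}

We assume (E) throughout this section. Let $\psi$ be the piecewise linear function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

\subsection{Adding noise}

Given $T$ and a small $\eta$, put $\chi=\psi(T^{10}\rho)$. Let $Q_\eta$ be the operator with kernel
$$c_\eta\,\chi(v)\chi(v')\,(1-\dist(v,v')/\eta)_+,$$
where $c_\eta$ is chosen so that $\sup Q_\eta1=1$. It is self-adjoint and contracts every $L^p$. If $\eta\le T^{-C}$, then $\|Q_\eta1-1\|_1\lesssim T^{-20}$, and $Q_\eta F$ has Lipschitz constant $O(\|F\|_\infty/\eta)$.

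We measure the distance between two orbit segments by the maximum of the distance at equal times.

\begin{lemma}\label{l=noise}
There is $C_2$ with the following property. Let $A$ and $B$ be functions of the orbit on $[-T,0]$ and $[0,T]$ respectively, bounded by $1$ and with Lipschitz constant $L\ge1$. If $\eta\le T^{-C_2}/L$, then
$$\int A\,Q_\eta B\,dm=\int AB\,dm+O(T^{-20}).$$
\end{lemma}

\begin{proof}
The left side is an integral over nearby vectors $v,v'$, with footpoints $x,x'$. Put $p=\gamma_v(-r)$ and $q=\gamma_{v'}(r')$, and average over $r,r'\in[T,T+1]$ with a smooth weight. Insert the cutoff $\psi(T^9\min\rho)$ for each of the segments $[p,x]$ and $[x',q]$. By \eqref{e=vol}, this changes both sides by $O(T^{-26})$.

By \eqref{e=polar}, we now integrate the kernel of $Q_\eta$ times a bounded function against
$$\frac{dp\,dq\,dx\,dx'}{j(p,x)\,j(x',q)},$$
modulo $\Gamma$. The bounded function is $LT^C$-Lipschitz in $(x,x')$.

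Fix $p,q$, and use a local orthonormal frame to define $\Xi(x,x')=(\dist(p,x),\exp_v^{-1}v')$. The equation $\Xi=(r,0)$ has a single solution, in which $x=x'$ lies on $[p,q]$. There
$$D\Xi(y,y')=(y^\parallel,\ y'-y,\ -U_-y'^\perp-U_+y^\perp),\qquad U_\pm\ge1/(T+1).$$
On the support of the integrand the same formula holds up to $O(\eta T^C)$. By Lemma~\ref{l=sphere} and the Riccati equation, $D\Xi^{\pm1}$, $D^2\Xi$ and $\nabla\log j$ are bounded by $T^C$ on a $T^{-C}$-neighborhood of this support.

By the inverse function theorem, we may therefore use $(r,\zeta)=\Xi$ as variables, where $|\zeta|\le\eta$. Freeze all factors except the kernel at $\zeta=0$. The error is $O(\eta LT^C)$ times the measure $dp\,dq\,dr/j(p,q)$, which has total mass $O(1)$ on the relevant range. The kernel integrates to $1+O(\eta T^C)$. What remains is independent of $\eta$, and letting $\eta\to0$ identifies it with the cut-off integral of $AB$.
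\end{proof}

\subsection{Absence of concentration}

For a function $F$ on $V$, put $M_r(F)(v)=\int_{-r}^rF(\varphi_sv)^2\,ds$ and $M=M_1$.

\begin{lemma}\label{l=conc}
For $h>0$ and $\tau$ large there is a set $\mathcal G$ with $m(V\setminus\mathcal G)\le\tau^{-8+h}$ and the following property. If $\|F\|_2,\|G\|_2\le2$, and $F^2,G^2$ have Lipschitz constant at most $\exp(2\tau^{1/3})$, then
$$\int_{\mathcal G}M_2(F\circ\varphi_{\tau/2})\,M_2(G\circ\varphi_{-\tau/2})\,dm\le\tau^h.$$
\end{lemma}

\begin{proof}
Let $\epsilon=\tau^{-h_1}$, where $h_1$ is small compared with $h$. Apply (E) on $[-\tau,\tau]$ with threshold $\epsilon$, obtaining $c$, and put $L=\tau^{\min(c,h_1)/2}$. Apply (E) again with a larger threshold $\epsilon'$, a power of $\tau$ such that $\nu\ge L^{-1/2}$ on $\{\rho\ge\epsilon'/2\}$. Let $\mathcal G$ be the set where both conclusions hold and $\rho\ge\tau^{-4}$ on $[-\tau,\tau]$.

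For an integer $|t|\le\tau/4$, let $E_t$ be the set of $v\in\mathcal G$ for which $\rho\ge\epsilon$ on $[t-L,t+L]$, and $\rho\ge\epsilon'$ on at least half of each of $[t-L,t]$ and $[t,t+L]$. Each $v\in\mathcal G$ lies in $E_t$ for at least half of these integers. So it suffices to bound the integral over each $E_t$ by $\epsilon^{-C}$.

Let $v\in E_t$ and $|s|,|s'|\le2$. Put $p=\gamma_v(s-\tau/2)$, $q=\gamma_v(s'+\tau/2)$ and $x=\gamma_v(t)$. Let $x'$ move in the ball $B$ about $x$ of radius $\epsilon^{C_3}$, with $C_3$ large. The segment $[p,x']$ stays within $O(\epsilon^{C_3})$ of $[p,x]$. By Lemma~\ref{l=sphere}, the distance is $O(e^{-\sqrt L/3})$ outside its last $L$ units of length. Hence $\rho\ge\tau^{-4}/2$ along it, and the quantity $D_l$ for the reversed segment is at most $\epsilon^{-C}+\tau^Ce^{-\sqrt L/3}$.

It follows that $j(p,x')\asymp j(p,x)$. Also, the initial vector $v(p,x')$ of the segment moves by at most $e^{-\sqrt\tau}$. The same holds for $[x'',q]$ and its final vector $v'(x'',q)$, for $x''\in B$. Since $U_\pm\ge\epsilon^C$ at $x$, formula \eqref{e=polar} gives
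$$\frac{G^2(v(p,x))\,F^2(v'(x,q))}{j(p,q)}\le\epsilon^{-C}\iint_{B\times B}\frac{1+G^2(v(p,x'))}{j(p,x')}\cdot\frac{1+F^2(v'(x'',q))}{j(x'',q)}\,dx'\,dx''.$$

For fixed $s$, integrate over $(p,q)$ modulo $\Gamma$. The left side gives the integral over $(v,s')$. Since $B$ is much smaller than the injectivity radius, $(p,x',x'',q)$ is determined modulo $\Gamma$ by the two segments in $N$. Their lengths range over intervals of bounded size. So by \eqref{e=polar} the right side contributes $O(\epsilon^{-C})$.
\end{proof}

\subsection{Two lemmas on divergence}

Fix $l\ge1$. The unit normals to the spheres of radius $l$ about $\gamma_v(l)$ and $\gamma_v(-l)$ define smooth distributions $E^s$ and $E^u$ on an open set of full measure. They are the graphs of $-U_-$ and $U_+$, and their sum is the contact distribution $\dot\varphi^\perp$.

A section $Z$ of $\dot\varphi^\perp$ splits as $Z^s+Z^u$, with $|Z^s|,|Z^u|\lesssim\rho^{-C}|Z|$. Let $\nabla^\perp$, $\nabla^s$ and $\nabla^u$ denote derivatives along $\dot\varphi^\perp$, $E^s$ and $E^u$.

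\begin{lemma}\label{l=div}
For small $\epsilon$ there is a function $D^*$, independent of $l$, with $\|D^*\|_{1.1}\le\epsilon^{-C}$ and the following property. If $Z$ is a Lipschitz section of $\dot\varphi^\perp$ supported in $\{\rho\ge\epsilon/2\}$, then
$$|\dv Z^s|+|\dv Z^u|\le\epsilon^{-C}\bigl(|\nabla^\perp Z|+|Z|\,D^*\circ\varphi_r\bigr)\qquad\text{for all }|r|\le1.$$
Moreover $\int\Phi\dv Z^s\,dm=-\int Z^s\Phi\,dm$ for every Lipschitz $\Phi$ with compact support in the domain of $\varphi_l$. The analogous formula holds for $Z^u$.
\end{lemma}

\begin{proof}
Let $D=D_\infty$. For a field of projections $\Pi$, the expression
$$\omega_\Pi(Z)=\dv(\Pi Z)-\tr(\Pi\nabla Z)$$
is tensorial in $Z$, and the trace involves only derivatives along the image of $\Pi$. The three forms $\omega_\Pi$ belonging to $E^s$, $E^u$ and $\mathbb R\dot\varphi$ add up to zero, and the last one vanishes. So it suffices to bound the form of $E^u$ on vectors in $E^u$, and likewise for $E^s$.

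Extend a vector of $E^u$ to the section $(W^\perp,U_+W^\perp)$, where $W$ is a local vector field on $N$. Use as coordinates the center $p=\gamma_v(-l)$ and the point $x$ on the sphere about $p$. By \eqref{e=polar}, the divergence of this section is the divergence of $W^\perp$ in that sphere, minus $W^\perp\log j$. By Lemma~\ref{l=sphere}, both this divergence and the trace term are $O(\rho^{-C}D(-v))$. This proves the inequality with
$$D^*(v)=\sup\{D(\varphi_rv)+D(-\varphi_rv):|r|\le1,\ \rho(\varphi_rv)\ge\epsilon/2\},$$
where the empty supremum is $0$.

The estimate of $D^*$ resembles the tail bound of Sinai and Chernov \cite{SC}. The kernel $\nu(\varphi_tv)e^{-\int_0^t\nu}\,dt$ has mass at most $1$, and so does its time reversal. By Jensen's inequality and the invariance of $m$,
$$\int D^{1.1}\,\nu\,dm\le\int(\rho^{-3}\nu^{-2})^{1.1}\,\nu\,dm.$$
By \eqref{e=vol} and (E), $1/\rho\in L^q$ for $q<4$ and $1/\nu\in L^q$ for $q<8$. Since $3.3/4+1.2/8<1$, the right side is finite. Finally, for $|r|\le1$ we have $D(\varphi_rv)\le e^2D(\varphi_{-1}v)$ and $\nu(\varphi_{-1}v)\gtrsim\rho(\varphi_rv)^{C_1}$. This gives the bound on $\|D^*\|_{1.1}$.

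To integrate by parts across the singular set of $E^u$, put $\chi_x=\psi(x^{-1}\min_{[-l,0]}\rho)$. Then
$$\int\Phi\chi_x\dv Z^s=-\int\chi_xZ^s\Phi+\int\chi_x\dv(\Phi Z)+\int\Phi\,Z^u\chi_x.$$
As $x\to0$, the second term on the right tends to $\int\dv(\Phi Z)=0$. The third is $O(x^2)$ by \eqref{e=vol}, since $|\nabla^u\chi_x|\lesssim1/x$.
\end{proof}

The next lemma is a contact version of Bogovski\u\i's solution of the divergence equation.

\begin{lemma}\label{l=solve}
Let $\epsilon$ be small, and let $H$ be Lipschitz and supported in $\{\rho\ge\epsilon\}$, with $\int H\,dm=0$ and $M(H)\le1$. Then $H=\dv Z$ for a Lipschitz section $Z$ of $\dot\varphi^\perp$ supported in $\{\rho\ge\epsilon/2\}$, with $\|\nabla^\perp Z\|_2+\sup M(Z)\le\epsilon^{-C}$.
\end{lemma}

\begin{proof}
Cover $\{\rho\ge\epsilon\}$ by Darboux charts for the contact form. By Moser's argument, their number, inverse radii and derivatives can be bounded by $\epsilon^{-C}$. Use a partition of unity, and move the resulting masses along chains of overlapping charts by means of bump functions. This reduces the problem to a function of mean zero supported well inside one chart.

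The chart is a ball in the Heisenberg group. There $m$ is Haar measure, the flow is central translation, and $\dot\varphi^\perp$ is spanned by left invariant fields $X_i,Y_i$ with $[X_i,Y_i]=\dot\varphi$. Let $\Upsilon$ be the fundamental solution of the sub-Laplacian. By \cite{Fo}, $\nabla^\perp\Upsilon$ is locally integrable and smooth away from the origin, and $H\mapsto\nabla^\perp\nabla^\perp(H*\Upsilon)$ is bounded on $L^2$.

Let $\chi_0$ be a cutoff equal to $1$ on a neighborhood of size $\epsilon^C$ of the support of $H$. Then $Z_0=\chi_0\,H*\nabla^\perp\Upsilon$ satisfies the required bounds. For $M(Z_0)$ this is Minkowski's inequality, since the flow is central.

The remainder $H-\dv Z_0$ is smooth, has mean zero, and has derivatives bounded by powers of $1/\epsilon$. So it is the divergence of a compactly supported field $Z_1+a\dot\varphi$ with such bounds, where $Z_1$ is tangent to $\dot\varphi^\perp$. Replace $a\dot\varphi$ by $(Y_1a)X_1-(X_1a)Y_1$, which has the same divergence.
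\end{proof}

\subsection{The Poincar\'e inequality}

\begin{proposition}\label{p=gap}
Fix $\delta\in(0,1)$ and let $\tau$ be large. Let $F,G$ be bounded by $\tau^{4-\delta}$, with Lipschitz constant at most $\exp(\tau^{1/3})$. If $\|F\|_2=1$ and $|\int F\,dm|\le1/\tau$, then $\|F\circ\varphi_\tau-G\|_2\ge\tau^{-\delta}$.
\end{proposition}

\begin{proof}
Suppose not. Put $F^s=F\circ\varphi_{\tau/2}$ and $F^u=G\circ\varphi_{-\tau/2}$, so that $\|F^s-F^u\|_2<\tau^{-\delta}$. Fix $h$ small compared with $\delta$, and put $\epsilon=\tau^{-h}$ and $l=\tau/2+1$.

\emph{Step 1: $F^s$ is not concentrated.} Write $M^s=M_2(F^s)$ and $M^u=M_2(F^u)$. Then $\|M^s-M^u\|_1\lesssim\tau^{-\delta}$. With $\mathcal G$ from Lemma~\ref{l=conc}, we have $\int_{V\setminus\mathcal G}M^s\lesssim\tau^{h-2\delta}$. Where $M^s>\tau^{2h}$,
$$M^s\le2|M^s-M^u|+2\tau^{-2h}M^sM^u.$$
So by Lemma~\ref{l=conc} the integral of $M^s$ over this set is $o(1)$. Averaging along the flow and using \eqref{e=vol}, we get
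\begin{equation}\label{e=ui}
\int_{\{M(F^s)>\tau^{2h}\}\cup\{\rho<2\epsilon\}}(F^s)^2\,dm\le o(1)+C\tau^{2h}\epsilon^3=o(1).
\end{equation}

\emph{Step 2: truncation.} Define
$$\theta^s=(1+\tau^{-3h}M(F^s))^{-1/2},\qquad
\chi^s=\psi\bigl(\tau^{10}\min_{[0,l]}\rho\bigr)\,\psi\Bigl(\tau^{h-1}\int_0^l\rho\Bigr),\qquad
\Phi^s=\chi^s\theta^sF^s,$$
where $\rho$ is evaluated along the orbit. Define $\theta^u,\chi^u,\Phi^u$ in the same way from $F^u$ and the interval $[-l,0]$. Put $\Delta=\Phi^s-\Phi^u$.

We have $M(\theta^sF^s),M(\theta^uF^u)\le2\tau^{3h}$ and
$$|\theta^s-\theta^u|^2\le(\theta^s)^2\,\tau^{-3h}M(F^s-F^u).$$
By the identity $\int A^2M(B)=\int M(A)B^2$, it follows that $\|\theta^sF^s-\theta^uF^u\|_2\lesssim\tau^{-\delta}$.

By (E) and \eqref{e=vol}, $m\{\chi^s\ne1\}\lesssim\tau^{-8+h}$. The minimum and the mean of $\rho$ on $[0,l]$ have bounded derivative along $E^s$, so
$$\|\nabla^s\chi^s\|_2\lesssim\tau^{10}\tau^{-29/2}+\tau^h\tau^{-4+h/2}\lesssim\tau^{-4+2h}.$$
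On the support of $\chi^s$ we have $\int_0^l\nu\gtrsim\tau^{1-C_1h}$. By Lemma~\ref{l=sphere}, $\nabla^s(\theta^sF^s)$ is therefore smaller there than any power of $\tau$. The same statements hold for $\chi^u$. Using the bound $\tau^{4-\delta}$ on $F$ and $G$, and \eqref{e=ui}, we conclude that
\begin{equation}\label{e=small}
\|\Delta\|_2+\|\nabla^s\Phi^s\|_2+\|\nabla^u\Phi^u\|_2\lesssim\tau^{2h-\delta},\qquad\|\Phi^s-F^s\|_2=o(1).
\end{equation}

\emph{Step 3: testing against a divergence.} The function $\psi(\rho/\epsilon)\Phi^s$ has integral $o(1)$. Subtract a multiple of a fixed bump function to obtain $H$ of mean zero. Then $\int\Phi^sH=1+o(1)$ and $M(H)\lesssim\tau^{3h}$. Write $H=\dv Z$ by Lemma~\ref{l=solve}. By Lemma~\ref{l=div},
$$\int\Phi^sH=-\int Z^s\Phi^s-\int Z^u\Phi^u+\int\Delta\dv Z^u.$$
The first two terms are $O(\tau^{Ch-\delta})$ by \eqref{e=small}. After averaging along the flow, the third is at most
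$$\tau^{Ch}\Bigl(\|\Delta\|_2+\int D^*\,M(Z)^{1/2}M(\Delta)^{1/2}\Bigr)\le\tau^{C'h}\bigl(\|\Delta\|_2+\|M(\Delta)^{1/2}\|_{11}\bigr).$$
Since $M(\Delta)\lesssim\tau^{3h}$, this is $O(\tau^{C''h-2\delta/11})$. For small $h$ all three terms tend to $0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t=criterion}]
We may assume that $F$ and $G$ have mean zero. Fix $\delta<1/20$ and put
$$k=\lceil t^{3\delta}\rceil,\qquad\tau=t/(2k),\qquad\eta_j=\exp(-t^{1/4})\,t^{-(C_2+1)j}.$$
Let $Q_j=Q_{\eta_j}$, with $T=t$, and let $\mathcal U$ be composition with $\varphi_\tau$. Define $F_0=F$ and $F_j=Q_j\mathcal U^{-1}F_{j-1}$. Lemma~\ref{l=noise}, applied for $j=1,\dots,2k$ in turn, gives
$$\Cor_t(F,G)=\int F_{2k}G+O(t^{-19})=\int F_k\cdot\mathcal UQ_{k+1}\cdots\mathcal UQ_{2k}G+O(t^{-19}).$$
Each $F_j$ is bounded by $1$, has mean $O(t^{-19})$, and has Lipschitz constant at most $\exp(2t^{1/4})$.

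A self-adjoint contraction $Q$ satisfies $\|A-Q^2A\|_2^2\le\|A\|_2^2-\|QA\|_2^2$. Take $A=\mathcal U^{-1}F_{j-1}$, normalize, and apply Proposition~\ref{p=gap} with time reversed. As long as $\|F_{j-1}\|_2\ge\tau^{-4+\delta}$, we get
$$\|F_j\|_2^2\le(1-\tau^{-2\delta})\|F_{j-1}\|_2^2.$$
Hence $\|F_k\|_2\le\tau^{-4+\delta}$. The other factor satisfies the same bound. So $|\Cor_t(F,G)|\lesssim\tau^{-8+2\delta}$, and $\delta$ is arbitrary.
\end{proof}

\section{Bounds on excursions to the boundary}\label{s=exc}

This section is devoted to the following result.

\begin{theorem}\label{t=E}
The WP geodesic flow has property \textup{(E)}.
\end{theorem}

\subsection{A single excursion}

The \emph{excursion} of a curve $\alpha$ along a geodesic $\gamma$ in $\T$ is the interval $\{t:f_\alpha(\gamma(t))\le c_0\}$, if it is nonempty. Each time lies in at most $d/2$ excursions, and each unit interval meets $O(1)$ of them.

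The \emph{size} $\mathsf s_\alpha$ of the excursion is the supremum of $\theta x^{-4}$ over all $x\le c_0$ and $\theta\le1/x$ such that $f_\alpha\le x$ on an arc of length $\theta$. Since $f_\alpha$ is Lipschitz,
\begin{equation}\label{e=depth}
1/\min f_\alpha\lesssim1+\mathsf s_\alpha^{1/3}.
\end{equation}

Put $P_\alpha(v)=\la v,K_\alpha\ra$. Along a geodesic of speed $\asymp1$, write $f$, $\ell$, $P$ and $r=|\pi_\alpha\dg|$ without the index. While $\alpha$ is short, \eqref{e=wolpert} gives
\begin{equation}\label{e=ode}
|f'|\lesssim r,\qquad|r'|\lesssim f^3,\qquad f''=3P^2f^{-7}+O(f^3),\qquad r^2\lesssim\ell''+f^4.
\end{equation}
Part (a) of the next lemma is a variant of an estimate in \cite[\S4.5]{BMW}.

\begin{lemma}\label{l=single}
\begin{enumerate}
\item[(a)] If $f$ has its minimum at $t_0$, then $r/f\lesssim1+(|t-t_0|+f(t_0))^{-1}$ on the excursion.
\item[(b)] If $f\le2x\le2c_0$ on an interval of length $\theta/2$, where $\theta\le1/x$, then $|P|\lesssim x^4/\theta$ somewhere in that interval.
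\end{enumerate}
\end{lemma}

\begin{proof}
(a) Clearly $r/f\lesssim1/f(t_0)$. Suppose that $r(t)/f(t)$ is large, and move from $t$ toward $t_0$. For a unit time, or until $t_0$ is reached, \eqref{e=ode} gives $r\ge r(t)/2$ and $\ell''\gtrsim r(t)^2$. Since $|\ell'(t)|\lesssim f(t)r(t)$, we get $|t-t_0|\lesssim f(t)/r(t)$.

(b) Otherwise \eqref{e=ode} makes $f''$ a large multiple of $x/\theta^2$ on the whole interval. This is incompatible with $0<f\le2x$.
\end{proof}

\subsection{Many large excursions are unlikely}

\begin{proposition}\label{p=many}
Fix $A$ and $k$. Let $\tau$ be large and $1\le l\le\tau$. Let $E$ be the set of $v\in V$ whose geodesic has the following properties on $[0,l+1]$:
\begin{enumerate}
\item $\rho\ge\tau^{-A}$ and $\int\|\dg\|^2\le\tau^{5/3}$;
\item each curve $\beta$ has $\min f_\beta\ge\tau^{-2}$ or $\max f_\beta\le\tau^{0.01}\min f_\beta$;
\item $[0,l]$ contains $k$ disjoint excursions of size at least $\tau^{4.9}$.
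\end{enumerate}
Then $m(E)\lesssim\tau^{1-k/25}$.
\end{proposition}

What matters in the application is that $4.9<5$. For the proof, put
$$\Lambda=\tau^{5/6},\qquad\sigma=\tau^{-3.85},\qquad\epsilon=1/\log\tau.$$
Where $f_\alpha\le2\epsilon$ and $\rho\ge\tau^{-A}/2$, the errors in Lemma~\ref{l=hess}(a) are smaller than any power of $\tau$. We omit them and treat $K=K_\alpha$ as a Killing field there. Then $\nabla^2K=R(\cdot,K)$, so \eqref{e=wolpert} and Lemma~\ref{l=curv}(b) give
\begin{equation}\label{e=K}
|K|+|\nabla K|+|\nabla^2K|+|R(K,\cdot)|\lesssim1.
\end{equation}

A \emph{kick} of amount $\xi$ about $\alpha$ moves the footpoint of a vector by the time-$\xi$ flow of $K_\alpha$, and carries the vector by parallel transport. The derivative of $P_\alpha$ with respect to $\xi$ is
$$\dot P_\alpha(v)=\la v,\nabla_KK\ra.$$
Along a geodesic in this region, $P_\alpha$ is constant and $\dot P_\alpha=-\frac12(|K|^2)'$.

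Let $\tilde E\subset T\T$ consist of the vectors with footpoint in a fundamental domain for $\Gamma$, direction in $E$, and length in $[1,1+1/l]$. Its Liouville volume is $\gtrsim m(E)/\tau$. We follow these vectors for time $l$.

A \emph{marking} of $v\in\tilde E$ is a choice of curves $\alpha_1,\dots,\alpha_k$ as in (3), in their order of occurrence, together with times $t_1,\dots,t_k$. We require that at time $t_i$ the function $f_{\alpha_i}$ is decreasing and lies in $[\epsilon^2,\epsilon]$, and that $|\dot P_{\alpha_i}|\ge\tau^{-2}$. The times $0,t_1,\dots,t_k,l$ are then separated by gaps $\gtrsim1$.

\begin{lemma}\label{l=shadow}
Let $v$ be marked, and let $|\xi_i|\le\sigma$. There is a path $\tilde\gamma$ on $[0,l]$, with the same endpoints as $\gamma_v$, which is geodesic except for a kick of amount $\xi_i$ about $\alpha_i$ at each time $t_i$. At equal times, the velocities of the two paths are within distance $O(\Lambda\sigma)$, and each $f_\beta$ agrees within a factor $2$. For fixed $\alpha_i,t_i,\xi_i$, the map $v\mapsto\dot{\tilde\gamma}(0)$ is injective, with Jacobian $\asymp1$.
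\end{lemma}

\begin{proof}
We continue $\gamma_0=\gamma_v$ through paths $\gamma_s$ with kicks $s\xi_i$ and fixed endpoints, for $0\le s\le1$. Assume inductively that each $f_\beta$ has changed by a factor of at most $2$, that the speed is $\asymp1$, and that $\int\|\dg_s\|^2\lesssim\Lambda^2$.

Identify the tangent spaces at the two ends of each kick by parallel transport, and denote jumps by brackets. The field $Y=\partial_s\gamma_s$ vanishes at $0$ and $l$, and is a Jacobi field between kicks. By \eqref{e=K}, at $t_i$ it satisfies
$$[Y]=\xi_iK+O(\sigma|Y|),\qquad[Y']=O(\sigma|Y|).$$
The first error comes from the differential of the twist. The second is an integral of $R(K,\cdot)\dg$ along the kick.

\emph{Step 1: the energy of $Y$.} Let $\e^2=\I(Y)$, summed over the pieces. Since $\int|\K Y|\lesssim\Lambda\e$, we have
$$\sup|Y|\lesssim\sqrt\tau\,\e+\sigma,\qquad\sup|Y'|\lesssim\Lambda\e.$$
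On an interval of length $\asymp1$ after $t_i$, the quantities $|K|$, $|K'|$ and $|\K K|$ are bounded. So $\la Y',K\ra$ has mean $O(\e)$ there. Its variation is also $O(\e)$, by Cauchy-Schwarz for the form $\K$. Integration by parts now gives
$$\e^2=-\sum_i[\la Y',Y\ra]\lesssim\sigma\e+\sigma\Lambda\e\sup|Y|+\sigma\sup|Y|^2.$$
Hence $\e\lesssim\sigma$, and
$$\sup|Y|\lesssim y:=\sqrt\tau\,\sigma,\qquad\sup|Y'|\lesssim\Lambda\sigma.$$
Without the terms $\xi_iK$, the same computation gives $Y=0$. So the implicit function theorem applies.

\emph{Step 2: very short curves.} Suppose that $\min f_\beta<\tau^{-2}$ in (2). Put $\bar f=\max f_\beta\lesssim\tau^{-1.99}$, $\pi=\pi_\beta$, $\zeta=\sup|\pi Y|$, and
$$\e_\beta^2=\int|\pi Y'|^2+\la\K\pi Y,\pi Y\ra.$$
The curve $\beta$ is not one of the $\alpha_i$. The twists preserve $f_\beta$, the metric and $J$, so their differentials commute with $\pi$. Together with \eqref{e=wolpert} and Lemma~\ref{l=curv}(b), this gives
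$$|\pi'|+|[\pi]|\lesssim\bar f^3,\quad|\pi\K(1-\pi)|\lesssim\bar f,\quad|\pi[Y]|\lesssim\sigma(\bar f+\zeta),\quad|\pi[Y']|\lesssim\sigma\bar fy.$$
As in Step 1, it follows that
$$\zeta\lesssim\sqrt\tau\,\e_\beta+\bar f\sigma,\qquad\sup|\pi Y'|\lesssim\Lambda\e_\beta+\bar f\tau y.$$
Integrating the derivative of $\la\pi Y,Y'\ra$ gives
$$\e_\beta^2\lesssim\bar f^3\tau y\Lambda\sigma+\zeta\bar f\tau y+\sigma(\bar f+\zeta)(\Lambda\e_\beta+\bar f\tau y).$$
Hence $\e_\beta\lesssim\bar f\tau^2\sigma$ and $\zeta\lesssim\bar f\tau^{2.5}\sigma$.

For these curves $f_\beta\gtrsim\tau^{-0.01}\bar f$, and for all others $f_\beta\gtrsim\tau^{-2}$. So \eqref{e=norms} gives
$$\sup\|Y\|\lesssim\tau^{2.51}\sigma,\qquad\Bigl(\int\|Y'\|^2\Bigr)^{1/2}\lesssim\tau^{2.01}\sigma.$$
Both bounds tend to $0$. The inductive assumptions therefore persist, and we reach $\tilde\gamma=\gamma_1$. Moreover,
\begin{equation}\label{e=w}
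\Bigl(\tau\int w^2\Bigr)^{1/2}\lesssim\tau^{3.01}\Lambda\sigma\le\tau^{-0.006}.
\end{equation}

\emph{Step 3: the Jacobian.} The map is injective because the endpoints determine $v$. It remains to show that the Jacobian of $\dg_s(0)\mapsto\gamma_s(l)$ changes by a bounded factor as $s$ varies. We factor it as in Hill's formula \cite{MM}.

Parametrize broken paths by the points $x_i$ just before the kicks and by the endpoint $x_{k+1}$. Let $\mathcal F_i$ be the incoming velocity at $t_i$ minus the outgoing one. The map
$$(x_1,\dots,x_{k+1})\mapsto(\dg(0),\mathcal F_1,\dots,\mathcal F_k)$$
is block triangular. Its determinant is $\pm\prod\J_i^{-1}$, where the $\J_i$ are the Jacobi determinants of the pieces. So on $\mathcal F=0$ the Jacobian in question is
$$|\det\mathcal B_s|\prod\J_i,\qquad\mathcal B_s=\partial\mathcal F/\partial(x_1,\dots,x_k).$$
By Proposition~\ref{p=det} and \eqref{e=w}, each $\J_i$ changes by a factor $1+o(1)$.

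Let $\mathcal Q_s(a)$ be the least index of a field along $\gamma_s$ that has no jumps, vanishes at the ends, and has the value $a_i$ at $t_i$. Every such field $W$ satisfies $\sup|W|^2\le\tau\I(W)$. A jump $u$ in a field can be removed by adding a cut-off parallel field, which changes $\sqrt\I$ by $O(\Lambda|u|)$.

Now $\la\mathcal B_sa,b\ra=\I(W_a,W_b)+O(\sigma|a||b|)$. Here $W_b$ is the minimizer for $b$, and $W_a$ is the broken Jacobi field produced by the displacement $a$, whose jumps are $O(\sigma|a|)$. Therefore
$$|\la\mathcal B_sa,b\ra-\mathcal Q_s(a,b)|\lesssim\sigma(\Lambda\sqrt\tau+\tau)\sqrt{\mathcal Q_s(a)\mathcal Q_s(b)}.$$

Finally, transport a minimizer from one value of $s$ to another by parallel transport in $s$. By Lemma~\ref{l=glaeser} and \eqref{e=w}, its index changes by a factor $1+o(1)$. By \eqref{e=K}, it acquires jumps of size $O(\sigma|a|)$, which we remove. Thus $\mathcal Q_s=(1+o(1))\mathcal Q_0$. The dimension $kd$ is fixed, so $\det\mathcal B_s\asymp\det\mathcal Q_0$.
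\end{proof}

\begin{proof}[Proof of Proposition~\ref{p=many}]
Since $|K_\alpha|^2\asymp f_\alpha^6$, the integral of $|\dot P_{\alpha_i}|$ over the allowed times $t_i$ is $\gtrsim\epsilon^6$. Hence
\begin{equation}\label{e=mark}
\epsilon^{6k}\,m(E)/\tau\lesssim\int dt_1\cdots dt_k\sum_{\alpha_1,\dots,\alpha_k}\int\prod_i|\dot P_{\alpha_i}(\varphi_{t_i}v)|\,dv,
\end{equation}
where the inner integral is over the vectors that admit this marking.

Fix the times, average over $\xi\in[-\sigma,\sigma]^k$, and change variables by Lemma~\ref{l=shadow}. Let $u_i$ be the velocity of $\tilde\gamma$ just after the $i$th kick. By \eqref{e=K}, $|\dot P_{\alpha_i}(u_i)|$ is at least half of $|\dot P_{\alpha_i}(\varphi_{t_i}v)|$.

Since the excursion has size at least $\tau^{4.9}$, Lemma~\ref{l=single}(b) gives $|P_{\alpha_i}|\lesssim\tau^{-4.9}$ at some later time on $\tilde\gamma$. Until then $f_{\alpha_i}\le2\epsilon$, and no other kick occurs because the excursions are disjoint. Thus $u_i$ lies in the set
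$$\Sigma_{\alpha_i}=\{f_{\alpha_i}\le2\epsilon,\ \ \rho\ge\tau^{-A}/2,\ \ |\dot P_{\alpha_i}|\ge\tau^{-2}/2,\ \ |P_{\alpha_i}|\le C\tau^{-4.9}\}.$$

Now fix $\dot{\tilde\gamma}(0)$ and the first $i-1$ kicks. At time $t_i$ there are at most $d/2$ choices of $\alpha_i$. As $\xi_i$ varies, $\dot P_{\alpha_i}$ changes by $O(\sigma)$. So if $u_i$ ever lies in $\Sigma_{\alpha_i}$, then $P_{\alpha_i}(u_i)$ is monotone in $\xi_i$. Consequently
$$\sum_{\alpha_i}\int_{-\sigma}^\sigma|\dot P_{\alpha_i}(u_i)|\,\mathbf 1_{\Sigma_{\alpha_i}}(u_i)\,d\xi_i\lesssim\tau^{-4.9}.$$
Apply this for $i=k,\dots,1$. The right side of \eqref{e=mark} is then $\lesssim(\tau\cdot\tau^{-4.9}/\sigma)^k=\tau^{-k/20}$.
\end{proof}

\subsection{Counting excursions}

\begin{proposition}\label{p=count}
Fix $\delta>0$. Outside a set of measure $O(T^{-10})$, we have $\rho\ge T^{-4}$ on $[0,T]$, and for each $\mathsf s\ge1$ the number of excursions of size at least $\mathsf s$ that meet $[0,T]$ is $O(1+T^{1+2\delta}\mathsf s^{-1/4.9})$.
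\end{proposition}

\begin{proof}
By \eqref{e=vol} we may assume $\rho\ge T^{-4}$. Then excursions inside $[0,T]$ have size at most $T^{20}$. Put $\tau_j=T^{j\delta/100}$ for $0\le j\le j_*=\lceil500/\delta\rceil$. Say that an excursion has level $j$ if its size is at least $\tau_j^{4.9}$, and that every excursion has level $0$.

Choose a large integer $k$, and then integers $k_{j_*}\ll\dots\ll k_0$, each large in terms of $\delta$, $k$ and the preceding ones. Let $l_j\ge1$ be the least length of a subinterval of $[0,T]$ that contains $k_j$ excursions of level $j$. Thus $l_{j_*}=\infty$. It suffices to show that $l_j\ge T^{-\delta}\tau_j$ for all $j$.

If this fails, choose $j$ minimizing $l_j/\tau_j$, and an interval $I$ realizing $l_j$. Put $\tau=\tau_j$, so that $\tau\ge T^\delta$ and $|I|\le\tau$. By minimality, $I$ contains fewer than $k_{j+1}$ excursions of level $j+1$, and $O(\tau/\tau_i)$ excursions of level $i$ for each $i\le j$.

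Call an excursion meeting $I$ \emph{special} if it has level $j+1$ or contains an endpoint of $I$. There are at most $k_{j+1}+d$ of these. By \eqref{e=depth}, the other excursions in $I$ satisfy
\begin{equation}\label{e=sum}
\sum1/\min f_\beta\lesssim\sum_{i\le j}(\tau/\tau_i)\,\tau_{i+1}^{4.9/3}\lesssim\tau^{1.65}.
\end{equation}

Cut $I$ at each time where a special $f_\beta$ attains its minimum or crosses a value $\tau^{-i/100}$, $i\ge1$. This makes $O(k_{j+1}+d)$ cuts. Since $k_j$ is large, there is an interval $[a,a+l+1]\subset I$ with integer endpoints, at distance at least $1$ from the cuts and from the ends of $I$, such that $[a,a+l]$ contains $k$ disjoint excursions of level $j$.

On this interval, condition (2) of Proposition~\ref{p=many} holds by construction and \eqref{e=sum}. By Lemma~\ref{l=single}(a), the special curves have $r/f=O(1)$. Together with \eqref{e=norms} and \eqref{e=sum}, the same lemma gives $\int\|\dg\|^2\lesssim\tau^{1.65}$. So (1) holds with $A=4/\delta$.

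Summing over $j$, $a$ and $l$, the set of such $v$ has measure $O(T^{2+\delta(1-k/25)})$. This is $O(T^{-10})$ for large $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{t=E}}

Let $\delta<1$. The set $\{t\in[0,T]:\rho\le T^{-\delta}\}$ is a union of intervals, each belonging to a different excursion of size $\gtrsim T^{3\delta}$. By Proposition~\ref{p=count}, applied with a much smaller parameter, there are at most $T^{1-c}$ of them. It remains to bound the measure of this set by $T^{1-c}$.

Put $\epsilon_i=T^{-\delta h^{d-i}}$ for $0\le i\le d$, with $h$ small. Wherever $\rho\le T^{-\delta}$, some interval $(\epsilon_{i+1},\epsilon_i]$ contains no $f_\beta$. Since $\epsilon_i=\epsilon_{i+1}^h$, Lemma~\ref{l=hess}(b) gives a curve $\alpha$ with
$$f_\alpha\le\epsilon_1\qquad\text{and}\qquad\ell_\alpha''\ge f_\alpha^{4+\delta/50}.$$
We say that $\alpha$ is \emph{repelled} at such a time.

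Fix $\alpha$ and a dyadic number $x$. Let $\theta$ be the measure of the set of times in $[0,T]$ at which $\alpha$ is repelled and $x/2<f_\alpha\le x$. Convexity of $\ell_\alpha$ gives $\theta^2x^{4+\delta/50}\lesssim x^2$. If $\theta$ is large, put $\theta_0=c\,\theta^{1/(1+\delta/100)}$. Then $f_\alpha\le1/\theta_0$ on a subinterval of $[0,T]$ of length $\theta_0$, so $\mathsf s_\alpha\ge\theta_0^5$. In all cases,
$$\theta\lesssim1+\mathsf s_\alpha^{0.202}.$$

Suppose that $\theta\ge T^{1-\delta/20}$, and put $x_0=T^{-1+\delta/10}$. Then $f_\alpha\le x_0$ on an interval of length $1/x_0$. On its middle half, convexity and \eqref{e=ode} give $\int r^2\lesssim x_0^3$. So the orbit spends time $\gtrsim1/x_0$ in the set where some curve has $f\le x_0$ and $r\lesssim x_0^2$. By \eqref{e=vol} and Markov's inequality, such orbits have measure
$$O(Tx_0^9)=O(T^{-8+0.9\delta}).$$
We discard them.

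On the remaining orbits, a curve is repelled for a total time
$$O\bigl(\log T\cdot\min(T^{1-\delta/20},\mathsf s_\alpha^{0.202})\bigr),$$
and it is repelled only if $\mathsf s_\alpha\gtrsim\epsilon_1^{-3}$. Sum over dyadic sizes, using Proposition~\ref{p=count} with a parameter $\delta'$. Since $1/4.9>0.204$, the total is
$$O\bigl(\log^2T\cdot(T^{1-\delta/20}+T^{1+2\delta'}\epsilon_1^{0.006})\bigr).$$
For small $\delta'$ this is at most $T^{1-c}$. \qed

\section{Decay of correlations and the central limit theorem}

\begin{proof}[Proof of Theorem~\ref{t=main}]
The upper bound follows from Theorems~\ref{t=criterion} and~\ref{t=E}. A function of $C^\vartheta$ norm $1$ is uniformly within $t^{-8}$ of a function whose Lipschitz constant is a power of $t$. This gives the H\"older statement.

For the lower bound we follow \cite{BMMW1}. Let $F\ge0$ be a fixed bump function with compact support. Put $x=c/t$ and
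$$G(v)=\max_\alpha\bigl(1-f_\alpha/x-|\pi_\alpha v|/x^2\bigr)_+.$$
This function is defined on $\mathcal M^1$ and has Lipschitz constant $O(t^2)$. By \eqref{e=vol}, $\int G\,dm\asymp t^{-8}$. If $c$ is small, \eqref{e=ode} shows that orbits through the support of $G$ keep $\rho\le2x$ for time $t$ in both directions. So $F\cdot G\circ\varphi_t=0$, and $|\Cor_t(F,G)|\asymp t^{-8}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t=clt}]
Let $A$ and $B$ be bounded functions of the orbit on $[-t^4,0]$ and $[0,t^4]$, with $\vartheta$-H\"older constants at most $t^4$. Approximate them by Lipschitz functions as above. Two applications of Lemma~\ref{l=noise}, with $T=2t^4$, replace them by $Q_\eta A$ and $Q_{\eta'}B$, where $\eta$ and $\eta'$ are powers of $t$. The upper bound on $V$ then gives
\begin{equation}\label{e=multi}
\Cor_t(A,B)=O(t^{-7}).
\end{equation}

Split a fourfold correlation of $F$ at its largest gap and apply \eqref{e=multi}. This shows that $\int_0^TF\circ\varphi_s\,ds$ has fourth moment $O(T^2)$. Its variance is $2T\int_0^\infty\Cor_t(F,F)\,dt+O(1)$.

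Now use Bernstein's method. Divide $[0,T]$ into blocks of length $T^{2/3}$, separated by gaps of length $T^{1/3}$. The gaps contribute variance $O(T^{2/3})$. By \eqref{e=multi}, the characteristic function of the normalized sum over the blocks differs from the product of their characteristic functions by $O(T^{1/3}\cdot T^{-7/3})$. Lyapunov's theorem for independent variables completes the proof.
\end{proof}

\end{document}
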